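# Classification of the optimizers of the fractional Sobolev and Hardy–Sobolev inequalities for $1<p\le 2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $1<p\le2$ we prove that the optimizers of the fractional Sobolev and Hardy–Sobolev inequalities in $\dot W^{s,p}(\mathbb R^N)$ are nondegenerate and unique up to symmetries. This holds in every dimension and for all admissible $s$ and weights. We also prove that every positive finite-energy solution of the Euler–Lagrange equation is an optimizer. Finally, we show that the conjectured Aubin–Talenti formula for the optimizers is false for every $p>1$, except in Lieb's conformal case. The main tool is an oscillation theorem for nonlocal operators that needs no extension problem.

## 1. Introduction

Let $N\ge1$, $0<s<1$, $1<p<N/s$ and $0\le\alpha<sp$. Put
$$\sigma=sp,\qquad a=\frac{N-\sigma}{p},\qquad b=\frac{N-\sigma}{p-1},\qquad p^*=\frac Na,\qquad q=\frac{N-\alpha}{a}>p .$$
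Write $K(x)=|x|^{-N-\sigma}$, $j(t)=|t|^{p-2}t$, $\delta u=u(x)-u(y)$, and
$$[u]^p=\iint|\delta u|^pK(x-y)\,dx\,dy,\qquad \mathcal D=\{u\in L^{p^*}(\mathbb R^N):[u]<\infty\}.$$
The fractional Hardy–Sobolev inequality states that $\big(\int|x|^{-\alpha}|u|^q\big)^{1/q}\le C[u]$ on $\mathcal D$. For $\alpha=0$ it is the fractional Sobolev inequality. Up to a constant factor, an optimizer satisfies
$$Au=|x|^{-\alpha}u^{q-1},\qquad\text{where}\quad \langle Au,\phi\rangle=\tfrac12\iint j(\delta u)\,\delta\phi\,K(x-y)\,dx\,dy. \tag{1}$$
Thus $A$ is the fractional $p$-Laplacian. A *solution* means a nonnegative, nonzero $u\in\mathcal D$ satisfying (1). If $u$ is a solution, so is $u_\lambda(x)=\lambda^au(\lambda x)$.

**Known results.** For $p=2$ and $\alpha=0$, Lieb [L] found the optimizers, Chen, Li and Ou [CLO] classified the solutions, and Dávila, del Pino and Sire [DPS] proved nondegeneracy. For $p=2$ and $\alpha>0$, Musina and Nazarov [MN] proved uniqueness and nondegeneracy of the optimizers; see also [ADG]. For the local $p$-Laplacian with $\alpha=0$, the classification was completed by Vétois [V] and Sciunzi [S].

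For $p\ne2$ and $s<1$ there is no conformal invariance, ODE or Caffarelli–Silvestre extension to use. Brasco, Mosconi and Squassina [BMS] (for $\alpha=0$) and Marano and Mosconi [MM] showed that optimizers exist, have one sign, are radially monotone and decay like $|x|^{-b}$. These papers conjecture that the optimizers are generated by
$$U(x)=(1+|x|^\gamma)^{-b/\gamma},\qquad \gamma=\frac{p-\alpha/s}{p-1}.\tag{2}$$
The decay estimates were recently extended to equations with a Hardy potential [LSW]. To our knowledge, neither uniqueness nor nondegeneracy was known for any $p\neq2$ in the range above, and (2) was undecided.

**Theorem 1 (classification).** *Let $1<p\le2$. There is a radial, strictly decreasing solution $u$ such that every solution equals $u_\lambda(\cdot-x_0)$ for some $\lambda>0$ and $x_0\in\mathbb R^N$, with $x_0=0$ if $\alpha>0$. The optimizers are exactly the nonzero multiples of these functions.*

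**Theorem 2 (nondegeneracy).** *Let $1<p\le2$ and let $u$ be as in Theorem 1. Consider the form*
$$Q_u(\phi)=\frac{p-1}{2}\iint|\delta u|^{p-2}|\delta\phi|^2K(x-y)\,dx\,dy-(q-1)\int|x|^{-\alpha}u^{q-2}\phi^2\,dx$$
*on those $\phi\in L^{p^*}$ for which both integrals are finite. Every element of its kernel is a linear combination of $Z=au+x\cdot\nabla u$ and, if $\alpha=0$, of $\partial_1u,\dots,\partial_Nu$.*

**Theorem 3 (the explicit formula fails).** *Let $1<p<N/s$ and $(p,\alpha)\neq(2,0)$. Then no positive multiple of $U$ solves (1). In particular, $U$ is not an optimizer.*

We do not settle uniqueness for $p>2$.

**Method.** The difference of two radial solutions is an eigenfunction of a linear nonlocal operator. For $p\le2$ the kernel of this operator satisfies a four-point inequality. We deduce that the second eigenvalue is simple and that its eigenfunction has nonzero weighted mean. We then vary the relative scale of the two solutions. The difference remains a second eigenfunction at every scale, but at one scale its mean vanishes.

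The use of sign changes of a second eigenfunction in nonlocal uniqueness problems goes back to Frank, Lenzmann and Silvestre [FL, FLS], who rely on the extension. Lu [Lu] compares solutions at all relative scales for the Hardy–Littlewood–Sobolev system, using total positivity of Riesz kernels of order at least two. Neither the extension nor that total positivity is available here. Section 6 replaces them.

## 2. Preliminaries

In Sections 2–8 we assume $1<p\le2$. A *profile* is a radial nonincreasing solution. We use three known facts about a solution $u$.

**(F1)** We have $u\in L^t(|x|^{-\alpha}dx)$ for $q\le t<\infty$ [MM, §5]. Hence $Au\in L^m_{\rm loc}$ for some $m>N/\sigma$, and $u$ is locally Hölder continuous. A Hölder norm on a ball is controlled by $\|u\|_{p^*}$ and the suprema of $u$ and $|Au|$ on a larger ball. See [GL, Theorem 1.2], and [BLS] for $p=2$.

**(F2)** The weak Harnack inequality $\inf_{B_{R/4}}u^{p-1}\ge cR^{-N}\int_{B_R\setminus B_{R/2}}u^{p-1}$ holds [IMS, Theorem 5.2]. In particular $u>0$.

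**(F3)** A profile satisfies $u\asymp(1+|x|)^{-b}$ [BMS; MM, Theorem 1.1].

The results of [BMS, MM] are stated for optimizers. Their proofs use only (1) and, for (F3), radial monotonicity.

### 2.1. The equation at a maximum point

**Lemma 1.** *Let $u,v\in\mathcal D$ be bounded and continuous. Put $w=u-v$ and $D(x,y)=j(\delta u)-j(\delta v)$. Suppose $Au-Av\le F$ in an open set $O$, where $F:O\to[-\infty,\infty)$ is continuous and locally integrable. Suppose the set $M$ of maximum points of $w|_O$ is nonempty and compact. Then some $x\in M$ satisfies*
$$\int_{\mathbb R^N}D(x,y)K(x-y)\,dy\le F(x).$$

*Proof.* Note that $D$ has the sign of $\delta w$. Shrink $O$ to a relatively compact neighbourhood of $M$. For small $\varepsilon>0$, the function $\zeta=(w-\max_Ow+\varepsilon)^+1_O$ lies in $\mathcal D$ and has compact support in $O$. Let $M_\varepsilon=\{\zeta>0\}$.

Test with $\zeta$ and discard the nonnegative contribution of $M_\varepsilon\times M_\varepsilon$. This gives a point $x_\varepsilon\in M_\varepsilon$ with
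$$\int_{M_\varepsilon^c}D(x_\varepsilon,y)K(x_\varepsilon-y)\,dy\le F(x_\varepsilon).$$
Along a subsequence $x_\varepsilon\to x\in M$. Apply Fatou's lemma in $O$ and dominated convergence outside $O$. ∎

### 2.2. The radial kernel

We regard radial functions as functions on $(0,\infty)$ with the measure $d\mu=|S^{N-1}|r^{N-1}dr$, which we often omit from integrals. The average of $K(x-y)$ over $|x|=r$, $|y|=\rho$ is the symmetric kernel
$$k(r,\rho)=\rho^{-N-\sigma}\kappa(r/\rho)\quad(r<\rho),\qquad \kappa(t)={}_2F_1\Big(\tfrac{N+\sigma}2,1+\tfrac\sigma2;\tfrac N2;t^2\Big)\asymp(1-t)^{-1-\sigma}.$$
The series has positive coefficients. Hence $\kappa$ is strictly increasing and $\log\kappa(e^t)$ is strictly convex. In particular, $k(r,\rho)$ strictly decreases when either point moves away from the other.

It follows that *profiles are strictly decreasing*. Indeed, on an interval where a profile is constant, $Au$ would be strictly increasing, whereas the right side of (1) is nonincreasing.

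For $\xi,\eta\ge0$, not both zero, put
$$\Phi(\xi,\eta)=\frac{\xi^{p-1}-\eta^{p-1}}{\xi-\eta}=(p-1)\int_0^1(\theta\xi+(1-\theta)\eta)^{p-2}d\theta\asymp(\xi+\eta)^{p-2}.$$
Difference quotients are read as derivatives when their arguments coincide. For two profiles $u,v$ define
$$J(r,\rho)=\Phi(|\delta u|,|\delta v|)\,k(r,\rho),\qquad \omega=\Phi(u,v),\qquad V=r^{-\alpha}\frac{u^{q-1}-v^{q-1}}{u-v}.$$

**Lemma 2.**

*(a) $J(r,\rho)$ strictly decreases when either point moves away from the other. Also $\rho^{N+\sigma}J(r,\rho)$ is nonincreasing in $\rho>r$.*

*(b) If $0\le r_1<r_2<r_3<r_4$ and $J_{il}=J(r_i,r_l)$, then*
$$J_{13}J_{24}<\min\{J_{12}J_{34},\ J_{14}J_{23}\}.\tag{3}$$

*(c) $J(r,\rho)/\omega(r)$ is increasing in $r\in(0,\rho)$, and $V/\omega$ is strictly decreasing.*

*Proof.* The function $\Phi$ is nonincreasing in each variable. This gives (a) and the first inequality in (3).

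By its integral formula, $\Phi$ is log-convex in each variable. With $m=p-1\le1$ and $\xi/\eta=e^{2t}$,
$$\partial_\xi\partial_\eta\log\Phi=\frac1{4\xi\eta}\Big(\frac{m^2}{\sinh^2mt}-\frac1{\sinh^2t}\Big)\ge0 .$$
So all second partial derivatives of $\log\Phi$ are nonnegative. Therefore, for $X,Y,Y'\in(0,\infty)^2$,
$$\Phi(X+Y)\,\Phi(X+Y')\le\Phi(X+Y+Y')\,\Phi(X).$$
Take for $Y,X,Y'$ the decrements of $(u,v)$ over $[r_1,r_2]$, $[r_2,r_3]$, $[r_3,r_4]$. The corresponding inequality for $k$ is strict, by convexity of $\log\kappa(e^t)$ (by monotonicity if $r_1=0$). This proves (b).

The inequality for $\Phi$ with $r_4=\infty$ gives the first part of (c). Finally, $r^\alpha V/\omega$ is the difference quotient of the strictly convex function $t^{(q-1)/(p-1)}$ at $u^{p-1}$ and $v^{p-1}$, so it is strictly decreasing. ∎

## 3. Radial symmetry

**Lemma 3.** *Every solution is a profile, after a translation if $\alpha=0$.*

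*Proof.* We first show that $|x|^au(x)\to0$ at infinity. Suppose instead that $|x_n|\to\infty$ and $|x_n|^au(x_n)\ge c$. Put $d_n(x)=(|x_n|/2-|x-x_n|)^+$, let $y_n$ maximize $d_n^au$, and set $\ell_n=u(y_n)^{-1/a}$. Then $\ell_n\le Cd_n(y_n)$.

The functions $\tilde u_n(z)=\ell_n^au(y_n+\ell_nz)$ equal $1$ at the origin. Both $\tilde u_n$ and $A\tilde u_n$ are uniformly bounded on a fixed small ball. By (F1), $\int_{|x|\ge|x_n|/2}u^{p^*}$ is bounded below, which is impossible.

We now use the direct method of moving planes, as in [CL]. Let $\Sigma=\{x_1>t\}$, where $t\ge0$ if $\alpha>0$. Let $x^*$ be the reflection of $x$ across $\partial\Sigma$, and put $u^*(x)=u(x^*)$ and $w_t=u-u^*$. In $\Sigma$ we have $Au-Au^*\le|x|^{-\alpha}(u^{q-1}-(u^*)^{q-1})$.

Call $t$ *bad* if $w_t$ is positive somewhere in $\Sigma$. At a point $x$ with $w_t(x)>0$,
$$D(x,y)+D(x,y^*)\ge j(u(x)-u(y))-j(u^*(x)-u(y))\ge(p-1)(u(x)+u(y))^{p-2}w_t(x).$$
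So for bad $t$, Lemma 1 gives a maximum point $x\in\Sigma$ with
$$\begin{aligned}&\int_\Sigma\big(K(x-y)-K(x-y^*)\big)D(x,y)\,dy\\&\qquad+(p-1)w_t(x)\int_\Sigma(u(x)+u(y))^{p-2}K(x-y^*)\,dy\le C|x|^{-\alpha}u(x)^{q-2}w_t(x).\end{aligned}\tag{4}$$
The first integrand is nonnegative.

Let $t$ stay bounded below. For large $|x|$, apply (F2) with $R=8|x|$ and Jensen's inequality on $\Sigma\cap(B_R\setminus B_{R/2})$. They bound the second integral below by $cu(x)^{p-2}|x|^{-\sigma}$. Thus $(|x|^au(x))^{q-p}\ge c$, so $x$ stays in a bounded set.

With $d=x_1-t$, inequality (4) then gives $d^{-\sigma}\le Cd^{-\alpha}$, so $d\ge d_0>0$. In particular, large $t$ are not bad.

The set of bad $t$ is relatively open. Suppose it is nonempty, with supremum $t_*$. As bad values increase to $t_*$, the points $x$ accumulate at an interior zero of $w_{t_*}\le0$. Fatou's lemma in the first term of (4) gives $w_{t_*}\equiv0$.

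If $\alpha>0$, then $t_*>0$ and this symmetry contradicts (1). So no $t\ge0$ is bad. If $\alpha=0$, bad values exist because $u$ is positive and tends to zero at infinity. Then $u$ is symmetric about $\{x_1=t_*\}$ and nonincreasing away from it. Applying this in every direction proves the lemma. ∎

## 4. Comparing the increments of two profiles

For $p<2$, the kernel $J$ is large where the profiles are flat. The next lemma shows that all profiles are comparably flat.

**Lemma 4.** *Let $u,v$ be profiles.*

*(a) $v$ is locally Lipschitz on $(0,\infty)$, and $r|v'|\le Lv$ for some constant $L$.*

*(b) If $p<2$, then $u-\varepsilon v$ is nonincreasing for small $\varepsilon>0$. Hence $|\delta u|\asymp|\delta v|$.*

*Proof.* (a) It suffices to find $L$ such that $w(r)=v(r)-(1+Lh)v(e^hr)\le0$ for all $h\in(0,1]$. Suppose $w$ has a positive maximum. Since $w(0)<0$ and $r^av$ is bounded, Lemma 1 gives a maximum point $r>0$ with
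$$\int D(r,\rho)k(r,\rho)\,d\mu(\rho)\le r^{-\alpha}\big(v(r)^{q-1}-v(e^hr)^{q-1}\big)\le Cr^{-\sigma}v(r)^{p-2}X,$$
where $X=w(r)+Lhv(r)$. The integrand is nonnegative. For $r<\rho<2r$, by (F3),
$$D(r,\rho)\ge(p-1)v(r)^{p-2}\big(w(r)-w(\rho)\big)\ge(p-1)v(r)^{p-2}\big(cX-v(\rho)+v(e^h\rho)\big).$$
Integrate over $(1+\eta)r<\rho<2r$, and use $\int_r^\infty(v(\rho)-v(e^h\rho))\,d\rho/\rho\le hv(r)$. We obtain
$$T_\eta X-C_\eta hv(r)\le CX,$$
where $T_\eta\to\infty$ as $\eta\to0$, and no constant depends on $L$ or $h$. Choosing $T_\eta\ge C+1$ and then $L>C_\eta$ gives a contradiction.

(b) Put $w=u-\varepsilon v$ and $F=r^{-\alpha}(u^{q-1}-\varepsilon^{p-1}v^{q-1})$. For small $\varepsilon$, $w$ is positive and tends to $0$ at infinity. Suppose it is not nonincreasing.

Among the pairs $0\le r_0<\rho_0$ maximizing $w(\rho_0)-w(r_0)$, choose one with $\rho_0-r_0$ minimal. Apply Lemma 1 to $w$ in $\{|x|>r_0\}$ and to $-w$ in $B_{\rho_0}$. This yields another maximizing pair $r\le r_0$, $\rho\ge\rho_0$ with
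$$F(\rho)-F(r)\ge\int\big[D(\rho,t)k(\rho,t)-D(r,t)k(r,t)\big]\,d\mu(t).\tag{5}$$

We have $w(r)=\min_{[0,\rho]}w$ and $w(\rho)=\max_{[r,\infty)}w$. Also $Dk=\tilde J\,\delta w$, where $\tilde J=\Phi(|\delta u|,\varepsilon|\delta v|)k$ satisfies Lemma 2(a). Hence the integrand in (5) is nonnegative:

- For $r<t<\rho$, both of its terms are nonnegative.
- For $t>\rho$, use $\tilde J(\rho,t)\ge\tilde J(r,t)$ and $w(\rho)-w(t)\ge(w(r)-w(t))^+$.
- For $t<r$, use $\tilde J(r,t)\ge\tilde J(\rho,t)$ and $w(t)-w(r)\ge(w(t)-w(\rho))^+$.

If $\alpha>0$, part (a) and $u\asymp v$ show that $F$ is strictly decreasing for small $\varepsilon$. This contradicts (5).

Let $\alpha=0$ and put $\Delta=v(r)-v(\rho)$. Then $u(r)-u(\rho)<\varepsilon\Delta$, and $F(\rho)-F(r)\le C\varepsilon^{p-1}v(r)^{q-2}\Delta$. For $t>\rho$, concavity of $\xi^{p-1}$ gives
$$D(\rho,t)-D(r,t)\ge(p-1)\Delta\big[\varepsilon^{p-1}v(r)^{p-2}-\varepsilon(u(\rho)-u(t))^{p-2}\big].$$
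Let $G=\{t:u(t)\le(1-C_0\varepsilon)u(r)\}$, with $C_0$ large and independent of $\varepsilon$. On $G$ we have $t>\rho$, and the bracket is at least half its first term. Since $D(\rho,t)\ge0$ and $k(\rho,t)\ge k(r,t)$ there, (5) implies
$$\int_Gk(r,t)\,d\mu(t)\le Cv(r)^{q-p}.$$

Suppose this occurs along a sequence $\varepsilon\to0$. If $r$ has a finite limit point, the left side is unbounded, by Fatou's lemma and the strict monotonicity of $u$. If $r\to\infty$, then by (F3) the left side is at least $cr^{-\sigma}$ and the right side is $o(r^{-\sigma})$. Both cases are impossible. ∎

## 5. The linear problem attached to two profiles

Fix profiles $u,v$. Put $\bar u=u+v$, $\Omega=r^{-\sigma}\bar u^{p-2}$, and
$$\mathcal E(\phi,\psi)=\tfrac12\iint J\,\delta\phi\,\delta\psi\,d\mu\,d\mu,\qquad H=\{\phi\in L^{p^*}\text{ radial}:\ \mathcal E(\phi):=\mathcal E(\phi,\phi)<\infty\}.$$
Hölder's inequality gives $[\phi]^2\le C[\bar u]^{2-p}\mathcal E(\phi)$. So $(H,\mathcal E)$ is a Hilbert space contained in $\mathcal D$. It contains $u$ and $v$, and it is stable under composition with Lipschitz functions vanishing at $0$. Subtracting the equations for $u$ and $v$ gives
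$$\mathcal E(u-v,\phi)=\int V(u-v)\phi\qquad(\phi\in H).\tag{6}$$
Moreover, with constants depending only on $q$,
$$V\asymp(r^a\bar u)^{q-p}\,\Omega.\tag{7}$$

Let $P_\ell$ denote $\mu$-averaging over the cells $((i-1)\ell,i\ell]$, $i\ge1$.

**Lemma 5.**

*(a) $\int\Omega\phi^2\le C\mathcal E(\phi)$ on $H$, with $C=C(N,s,p)$.*

*(b) For compact $I\subset(0,\infty)$ and small $\ell$, we have $\int_I|\phi-P_\ell\phi|^2\le C\ell^\sigma\mathcal E(\phi)$. Here $C$ depends on the profiles only through an upper bound for $\bar u$ near $I$.*

*Proof.* Write $\|\cdot\|$ for the norm of $L^2(\Omega\,d\mu)$. For $2r\le\rho\le3r$ we have $J\ge cr^{-N}\Omega(r)$. So there is $\theta\in[2,3]$ such that $\psi=\phi-\phi(\theta\,\cdot)$ satisfies $\|\psi\|^2\le C\mathcal E(\phi)$.

Since $\bar u^{p-2}$ is nondecreasing, $\|\psi(\theta^n\cdot)\|^2\le\theta^{-n(N-\sigma)}\|\psi\|^2$. Summing the series $\phi=\sum_{n\ge0}\psi(\theta^n\cdot)$, which converges in $L^{p^*}$, proves (a).

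Part (b) follows from the bound $J\ge c\ell^{-1-\sigma}$ within each cell meeting $I$. ∎

We refer to the following consequence as *compactness*; it also applies when the profiles vary. A sequence of bounded energy has a subsequence converging in $L^2_{\rm loc}(0,\infty)$ and almost everywhere. Fatou's lemma bounds the energy of the limit. By (a) and (7), the set where $r^a\bar u$ is small contributes uniformly little to $\int V\phi^2$.

In particular, $H$ embeds compactly in $L^2(V)$. Let $0<\nu_1\le\nu_2\le\cdots$ be the eigenvalues of $\mathcal E$ relative to $\int V\phi^2$. Put
$$\beta(f,g)=\iint J(r,\rho)f(r)g(\rho)\,d\mu\,d\mu .$$
If $f,g\in H$ are nonnegative and $fg=0$, then $\mathcal E(f,g)=-\beta(f,g)$. So first eigenfunctions have one sign, and two nonnegative eigenfunctions cannot be orthogonal. Hence $\nu_1<\nu_2$, and all higher eigenfunctions change sign.

**Lemma 6.** *Every eigenfunction $\phi$ satisfies $V\phi\in L^1(\mu)$.*

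*Proof.* Fix $\theta\in(0,1)$. Test the equation with $\phi\max(|\phi|,\varepsilon)^{\theta-1}$, and put $\psi=\phi\max(|\phi|,\varepsilon)^{(\theta-1)/2}$. By Cauchy–Schwarz, $\mathcal E(\psi)\le C\int V\psi^2$, with $C$ independent of $\varepsilon$.

Since $V/\Omega\to0$ at $0$ and at $\infty$, Lemma 5(a) gives $\int\Omega\psi^2\le C\int_IV\psi^2$ for a fixed compact interval $I$. Letting $\varepsilon\to0$, we get $\int\Omega|\phi|^{1+\theta}<\infty$.

The ratio $V/\Omega$ is bounded and decays like a power, so $\int\Omega\,(V/\Omega)^{1+1/\theta}<\infty$ for small $\theta$. Hölder's inequality finishes the proof. ∎

**Lemma 7.** *If $f\in H$ and $r_0>0$ is a density point of $\{f=0\}$, then $f1_{(0,r_0)}\in H$.*

*Proof.* The set $S=\{f=0\}\cap(r_0,\infty)$ occupies a fixed proportion of every interval $(r_0,t)$ with $t\le2r_0$. By Lemma 2(a), for $r<r_0$,
$$\int_{r_0}^\infty J(r,\cdot)\le C\int_{r_0}^{2r_0}J(r,\cdot)\le C\int_SJ(r,\cdot).$$
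Multiplying by $f(r)^2$ and integrating bounds the interaction across $r_0$ by $C\mathcal E(f)$. ∎

## 6. The oscillation theorem

**Proposition 8.** *The eigenvalue $\nu_2$ is simple, and its eigenfunction $\phi$ satisfies $\int V\phi\ne0$.*

Call a vector *good* if it changes sign at most twice, ignoring zeros. Call a function *good* if, up to an overall sign, it is a.e. $\ge0$, $\le0$, $\ge0$ on three consecutive, possibly empty, intervals covering $(0,\infty)$. Limits almost everywhere of good functions are good.

Let $\mathcal M$ be the class of real symmetric $n\times n$ matrices with negative off-diagonal entries $-\beta_{il}$, where the $\beta_{il}$ satisfy (3) for every increasing quadruple of indices. The diagonal is arbitrary. Eigenvalues are listed in increasing order.

We close $(0,\infty)$, or $\{1,\dots,n\}$, into a circle. Condition (3) is invariant under cyclic permutations. It says that the product over the diagonals of a quadrilateral is smaller than each product over opposite sides.

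### Step 1. Consequences of Morse index one

This step applies both to $\mathcal E$ and to matrices in $\mathcal M$. Let $\phi$ be a second eigenfunction. Put $Q(\psi)=\mathcal E(\psi)-\nu_2\int V\psi^2$ and $g=\phi^-$.

Suppose $\phi^+=f+f'$, where $f,f'\in H$ are nonzero and nonnegative and $ff'=0$. From $Q(\phi,f)=Q(\phi,f')=0$ we get
$$Q(tf+t'f')=\beta(f,f')(t-t')^2-\beta(f,g)\,t^2-\beta(f',g)\,t'^2 .$$
This form cannot be negative definite. By Cauchy–Schwarz, it follows that
$$\frac{\beta(f,f')}{\beta(f,g)}+\frac{\beta(f,f')}{\beta(f',g)}\ge1.\tag{8}$$

Now let $\phi$ be good. Then $\phi^+$ and $\phi^-$ are carried by two minimal closed arcs that do not overlap. These are separated by two possibly empty gaps.

Write $\beta(f,r)=\int J(\cdot,r)f$. Call $r$ *balanced* if $\phi(r)=0$ and $\beta(\phi^+,r)=\beta(\phi^-,r)<\infty$. For functions, we also require $r$ to be a density point of $\{\phi=0\}$.

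**Claim.** *No balanced point is interior to either arc, and each gap contains at most one.*

Suppose a balanced point $r$ is interior to the positive arc. It splits $\phi^+$ into $f+f'$, with $f,r,f',g$ in cyclic order. The pieces lie in $H$ by Lemma 7, applied at $r$ and at a density point of $\{\phi<0\}$. By (3),
$$\frac{\beta(f,f')}{\beta(f,g)}+\frac{\beta(f,f')}{\beta(f',g)}<\frac{\beta(f',r)+\beta(f,r)}{\beta(g,r)}=1,$$
contradicting (8). The negative arc is treated in the same way.

If $\phi^+,r,\rho,\phi^-$ are in cyclic order, then (3) gives $\beta(\phi^+,\rho)\beta(\phi^-,r)<\beta(\phi^+,r)\beta(\phi^-,\rho)$. So $r$ and $\rho$ are not both balanced. This proves the claim.

### Step 2. Every second eigenvector of a matrix in $\mathcal M$ is good

Every zero entry of an eigenvector is balanced. By the claim, a good second eigenvector stays good however signs are assigned to its zero entries. It therefore lies in the interior of the closed set of good vectors.

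The projective space of an eigenspace is connected. So for each matrix, either all second eigenvectors are good or none is. By compactness of the unit sphere, both of the following conditions on a matrix are closed:

- some unit second eigenvector is good;
- some unit second eigenvector is not interior to the set of good vectors.

These conditions partition $\mathcal M$. The class $\mathcal M$ is connected, since it is convex in the coordinates given by $\log\beta_{il}$ and the diagonal. So one example suffices.

Take $\beta_{il}=\varepsilon^{\sqrt{|i-l|}-1}$ with $0<\varepsilon<1$, and the diagonal of the Laplacian of a path. This matrix is in $\mathcal M$ and tends to the path Laplacian as $\varepsilon\to0$. The second eigenvalue of the latter is simple, with a strictly monotone eigenvector. So the second eigenvector is good for small $\varepsilon$.

### Step 3. There is a good second eigenfunction

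We prove this for every weight $\tilde V\asymp V$ in place of $V$.

Let $h=2^{-n}$. On each product of two distinct cells of length $h$, replace $J$ by its value at the two outermost endpoints. This defines a kernel $J^h\le J$ with $J^h\to J$, and a form $\mathcal E^h$ on step functions.

Lemma 5 holds for these forms, uniformly in $h$. In (a), only $r\ge h/3$ matters, and there the lower bound on the kernel persists by (F3). In (b), take $\ell$ to be a multiple of $h$.

By Jensen's inequality, $\mathcal E^h(P_h\phi)\le\mathcal E(\phi)$ for $\phi\in H$, and $P_h\phi\to\phi$ in $L^2(\tilde V)$. The step function $\psi=P_h\phi$ lies in $L^{p^*}$, so it tends to $0$ at infinity. It is approximated, in both $\mathcal E^h$ and $L^2(\tilde V)$, by the finitely supported functions $\operatorname{sgn}(\psi)(|\psi|-\varepsilon)^+$.

We may therefore restrict $\mathcal E^h$ to functions supported in sufficiently many initial cells, so that its first two eigenvalues exceed those of $\mathcal E$ by at most $o(1)$. The resulting matrix belongs to $\mathcal M$ by Lemma 2. This remains true after the positive diagonal scaling that normalizes the weight. By Step 2, its second eigenvector is good.

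By compactness, the first two discrete eigenfunctions converge along a subsequence to an orthonormal pair in $L^2(\tilde V)$. Their energies are at most the first and second eigenvalues of $\mathcal E$, respectively.

The limits belong to $H$. Indeed, a function with $[\phi]<\infty$ differs from an element of $L^{p^*}$ by a constant. Here that constant is zero, by Lemma 5(a) and the facts that $\int\Omega\phi^2<\infty$ and $\int\Omega=\infty$. Hence the limits are first and second eigenfunctions, and the second is good.

### Step 4. If $\nu_2$ is multiple, some good second eigenfunction has $\int V\phi=0$

Let $E$ be the second eigenspace. Let $\mathcal S$ be the linear space of quadratic forms $\int W\phi^2$ on $E$, where $W$ is bounded with compact support in $(0,\infty)$. Being finite-dimensional, $\mathcal S$ is closed. So it contains $\phi\mapsto\phi(r)^2$ for almost every $r$.

Apply Step 3 to $V+\varepsilon W$ and let $\varepsilon\downarrow0$. By first-order perturbation theory for compact self-adjoint operators, normalized second eigenfunctions accumulate at maximizers of $\int W\phi^2$ on the unit sphere of $E$. Thus every form in $\mathcal S$ has a good maximizer.

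Impose $\dim E-2$ independent conditions $\phi(r_i)=0$ to obtain a plane $\Pi\subset E$. Subtracting $\Lambda\sum_i\phi(r_i)^2$ and letting $\Lambda\to\infty$, we see that every form in $\mathcal S$ has a good maximizer on the unit circle of $\Pi$.

Suppose three point evaluations on $\Pi$ are pairwise non-proportional. Their squares span all quadratic forms on $\Pi$, so every element of $\Pi$ is good. Some nonzero element has $\int V\phi=0$, as required.

Otherwise $\Pi$ has a basis $\phi,\psi$ with $\phi\psi=0$ a.e. We show that this is impossible. The function $\phi$ is good, because it spans the maximizers of minus the square of an evaluation. For bounded Lipschitz $\Theta$, test its equation with $\zeta=\Theta(\bar u)\min(|\psi|,1)\in H$. This gives the absolutely convergent identity
$$\int\zeta(r)\big[\beta(\phi^+,r)-\beta(\phi^-,r)\big]\,d\mu(r)=0 .$$
Since $\bar u$ is continuous and strictly monotone, almost every point of $\{\psi\ne0\}$ is balanced for $\phi$. This contradicts the claim in Step 1.

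### Step 5. A good second eigenfunction has $\int V\phi\neq0$

Suppose $\int V\phi=0$. After a change of sign, $\phi=f-g+f'$. Here $f,g,f'\ge0$ are carried by $(0,c_1)$, $(c_1,c_2)$, $(c_2,\infty)$ respectively, and $g,f'\ne0$. The function $f$ may vanish. All three lie in $H$ by Lemma 7.

For $T>c_2$, let $\chi$ minimize $\mathcal E$ among the functions in $H$ that are $\ge1$ on $(0,T)$. By truncation, $0\le\chi\le1$. The function $z=1-\chi$ is nonzero and vanishes on $(0,T)$.

Minimality gives $\mathcal E(\chi,\zeta)\ge0$ for every nonnegative $\zeta\in H$. If $\zeta$ also vanishes beyond $T$, then $\mathcal E(\chi,\zeta)=\beta(\zeta,z)$. Comparing $\phi^+$ with $\min\{\phi^+,\,n(\bar u-\bar u(T))^+\}$ and letting $n\to\infty$, we get
$$\mathcal E(\chi,\phi^+)\ge\beta(f+f'_T,z),\qquad f'_T=f'1_{(0,T)}.$$
On the other hand, $\mathcal E(\chi,\phi)=\nu_2\int V\phi\chi=-\nu_2\int V\phi z\le0$. Therefore
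$$\beta(f,z)+\beta(f'_T,z)\le\beta(g,z).\tag{9}$$

*Case $f=0$.* By Lemma 2(c), $\beta(z,r)/\omega(r)$ is positive and increasing on $(0,T)$. Comparing it with its value at $c_2$, we deduce from (9) that $\int\omega f'_T\le\int\omega g<\infty$. Let $T\to\infty$. Since $V/\omega$ is strictly decreasing, it follows that $\int Vf'<\int Vg$. This contradicts $\int V\phi=0$.

*Case $f\ne0$.* The supports of $f,g,f'_T,z$ occur in this order. For large $T$, Lemma 2(b) and (a) give
$$\frac{\beta(f,f'_T)}{\beta(g,f'_T)}\le\frac{\beta(f,z)}{\beta(g,z)},\qquad \frac{\int f'_T}{\int g}\le\frac{\beta(f'_T,z)}{\beta(g,z)}.$$
Add these inequalities, use (9), and let $T\to\infty$:
$$\frac{\beta(f,f')}{\beta(g,f')}+\frac{\int f'}{\int g}\le1 .$$
By Lemma 2(a), $\beta(f,f')/\beta(f,g)<\int f'\big/\int g$. This contradicts (8).

Steps 4 and 5 show that $\nu_2$ is simple. Steps 3 and 5 then complete the proof of Proposition 8. ∎

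## 7. Proof of Theorem 1

Fix profiles $u,v$. Let $\mathcal E_\lambda$, $V_\lambda$ and $\nu_i(\lambda)$ be attached to the pair $(u,v_\lambda)$.

**Lemma 9.** *The function $\nu_2(\lambda)$ is upper semicontinuous, and $\nu_3(\lambda)$ is lower semicontinuous. Moreover, $\nu_3(\lambda)>1$ for large $\lambda$.*

*Proof.* Fix $\lambda_0$. By Lemma 4(b), or trivially if $p=2$,
$$J_\lambda\le|\delta u|^{p-2}k\le CJ_{\lambda_0}.$$
Also $V_\lambda\asymp V_{\lambda_0}$ uniformly for $\lambda$ near $\lambda_0$. Dominated convergence on the span of the first two eigenfunctions at $\lambda_0$ proves the first assertion.

For the second, let $\lambda_n\to\lambda_0$. In the span of the first three eigenfunctions at $\lambda_n$, choose a normalized function orthogonal in $L^2(V_{\lambda_0})$ to the first two eigenfunctions at $\lambda_0$. Compactness gives $\nu_3(\lambda_0)\le\liminf\nu_3(\lambda_n)$.

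For the third, suppose $\lambda_n\to\infty$ and $\nu_3(\lambda_n)\le1$. Then there are $\phi_n$ with
$$\mathcal E_{\lambda_n}(\phi_n)\le1=\int V_{\lambda_n}\phi_n^2,\qquad\int_1^2\phi_n\,d\mu=\int_{1/\lambda_n}^{2/\lambda_n}\phi_n\,d\mu=0 .$$
The rescaling $\phi\mapsto\lambda_n^{-a}\phi(\cdot/\lambda_n)$ preserves both forms and replaces the pair of profiles by $(u_{1/\lambda_n},v)$. By compactness, along a subsequence $\phi_n\to\phi$ and $\lambda_n^{-a}\phi_n(\cdot/\lambda_n)\to\psi$ in $L^2_{\rm loc}(0,\infty)$. Both limits lie in $\mathcal D$ and have mean zero on $(1,2)$.

For large $R$, the function $r^a(u+v_{\lambda_n})$ is uniformly small outside the two intervals $[1/R,R]$ and $\lambda_n^{-1}[1/R,R]$. These intervals are eventually disjoint. So no weighted mass is lost, and Fatou's lemma gives $R_u(\phi)+R_v(\psi)\le0$, where
$$R_u(\phi)=\tfrac12\iint|\delta u|^{p-2}|\delta\phi|^2k-\int r^{-\alpha}u^{q-2}\phi^2 .$$

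Let $\phi^{(m)}$ be the truncation of $\phi$ at $\pm m$. Test (1) with $(\phi^{(m)})^2/(u+\varepsilon)$, and let $\varepsilon\to0$ and $m\to\infty$. Picone's identity and Fatou's lemma give
$$R_u(\phi)\ge\tfrac12\iint|\delta u|^{p-2}\,u(r)u(\rho)\,|\delta(\phi/u)|^2\,k .$$
The same holds for $R_v(\psi)$. So $\phi$ and $\psi$ are multiples of $u$ and $v$. The mean conditions force both to vanish, although their total weighted mass is $1$. ∎

**Lemma 10.** *If $u\ne v_\lambda$ for all $\lambda>\lambda_0$, where $\lambda_0>0$, then $\nu_2(\lambda_0)\ge1$.*

*Proof.* By Lemma 9, the set $G=\{\lambda>\lambda_0:\nu_3(\lambda)>1\}$ is open and nonempty. By (6), $1$ is an eigenvalue for every $\lambda>\lambda_0$, so $\nu_2\ge1$ on $G$.

By upper semicontinuity, $\nu_2\ge1$ on $\overline G$. Proposition 8 then gives $\nu_3>1$ on $\overline G$. Hence $G=(\lambda_0,\infty)$, and $\lambda_0\in\overline G$. ∎

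Suppose now that $u\ne v_\lambda$ for every $\lambda$. By (F3) and scaling,
$$\int|x|^{-\alpha}v_\lambda^{q-1}=\lambda^{-a}\int|x|^{-\alpha}v^{q-1}<\infty .$$
So there is $\lambda_0$ for which $w=u-v_{\lambda_0}$ satisfies
$$\int V_{\lambda_0}w=\int|x|^{-\alpha}\big(u^{q-1}-v_{\lambda_0}^{q-1}\big)=0 .$$
Thus $w$ is a sign-changing eigenfunction with eigenvalue $1$. By Lemma 10 it is a second eigenfunction, which contradicts Proposition 8.

Hence any two profiles are dilates of each other. Lemma 3 and the existence of optimizers complete the proof. ∎

## 8. Proof of Theorem 2

**Radial functions.** Take $v=u$. Then $Q_u(\phi)=\mathcal E_1(\phi)-\int V_1\phi^2$ for radial $\phi$, and the first eigenfunction is $u$. Lemma 10 gives $\nu_2(1)\ge1$.

By Lemma 4(a), the quotients $(u_\lambda-u)/(\lambda-1)$ are bounded by $Cu$ and tend to $Z$ a.e. as $\lambda\to1$. So (6) and Fatou's lemma give $Q_u(Z)\le0$. Also $Z\neq0$, and $\int V_1uZ=0$ by scale invariance. Hence $\nu_2(1)=1$, with eigenfunction $Z$. By Proposition 8, $Z$ spans the radial kernel.

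**Odd functions.** Let $\phi$ be odd in $x_1$, with $Q_u(\phi)=0$. Put $m=\int|x|^{-\alpha}u^q$. Since $u$ is an optimizer,
$$d(f)=\tfrac12[f]^p-m^{1-p/q}\Big(\int|x|^{-\alpha}|f|^q\Big)^{p/q}\ge0\qquad(f\in\mathcal D).$$
Expand $d(u+t\phi)$. For the first term use dominated convergence and
$$0\le|\xi+\eta|^p-|\xi|^p-pj(\xi)\eta\le C|\xi|^{p-2}\eta^2 .$$
For the second term use Fatou's lemma. This gives $d(u+t\phi)\le\frac p2t^2Q_u(\phi)+o(t^2)$. Hence $f=|u+t\phi|$ satisfies $d(f)=o(t^2)$.

Fix $\tau\in\mathbb R$, with $\tau>0$ if $\alpha>0$. Let $*$ denote reflection across $\{x_1=\tau t\}$. Along a sequence $t\downarrow0$,
$$\frac{f-f^*}{2t}\to\psi_\tau:=\phi+\tau\,\partial_1u\qquad\text{a.e. in }\{x_1>0\}.$$

Polarize $f$, placing the smaller of $f$ and $f^*$ in $\Sigma=\{x_1>\tau t\}$. This lowers $\frac12[f]^p$ by
$$p(p-1)\int_{\Sigma\cap\{f>f^*\}}\int_{\Sigma\cap\{f<f^*\}}\big(K(x-y)-K(x-y^*)\big)\int_{f^*(x)}^{f(x)}\!\int_{f(y)}^{f^*(y)}|\xi-\eta|^{p-2}\,d\eta\,d\xi\,dy\,dx .$$
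It raises $\int|x|^{-\alpha}f^q$ by
$$\int_\Sigma\big(|x^*|^{-\alpha}-|x|^{-\alpha}\big)\big(f^q-(f^*)^q\big)^+dx .$$
Both quantities are nonnegative. Since $d\ge0$, both are $o(t^2)$. Divide by $t^2$ and apply Fatou's lemma.

If $\alpha>0$, the second quantity gives $\psi_\tau\le0$ on $\{x_1>0\}$ for every $\tau>0$. So $\phi\le0$ there. The same applies to $-\phi$, and thus $\phi=0$.

If $\alpha=0$, the first quantity shows that each $\psi_\tau$ has one sign on $\{x_1>0\}$. The sets $\{\tau:\psi_\tau\ge0\}$ and $\{\tau:\psi_\tau\le0\}$ are closed proper subsets covering $\mathbb R$, so they intersect. Thus $\phi$ is a multiple of $\partial_1u$.

**Conclusion.** The kernel is invariant under orthogonal maps. If it contains a nonzero odd function, then $\alpha=0$ and it contains every $\partial_iu$. In that case, subtract from a given kernel element its $L^2(V_1)$-projection onto these functions. In either case, what remains has zero odd part with respect to every hyperplane through the origin. It is therefore radial, and so a multiple of $Z$. ∎

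## 9. Proof of Theorem 3

Here $p>1$ is arbitrary. For the smooth radial functions $f$ considered below, all of which have $f'<0$,
$$Af(r)=r^{-\sigma}\,\mathrm{p.v.}\!\int_{\mathbb R}j\big(f(r)-f(re^t)\big)\,e^{(N-\sigma)t/2}\Lambda(t)\,dt,\tag{10}$$
where $\Lambda(t)=|S^{N-1}|e^{-(N+\sigma)|t|/2}\kappa(e^{-|t|})$ is even and $O(|t|^{-1-\sigma})$.

Take $r=1$ and write $f(1)-f(e^t)=t\,m(t)$. The part $|t|<\log2$ of (10) equals the absolutely convergent integral
$$\int_{|t|<\log2}j(t)\Lambda(t)\big[m(t)^{p-1}e^{(N-\sigma)t/2}-m(0)^{p-1}\big]\,dt .$$
We call this the *near part*. It is a locally Lipschitz function of $f\in C^2[\frac12,2]$ on the open set where $f'<0$.

**Case $\alpha>0$.** As $r\to0$, the functions $\rho\mapsto r^{-\gamma}(U(r\rho)-1)$ converge in $C^2[\frac12,2]$ to $-(b/\gamma)\rho^\gamma$. So the near part of $AU(r)$ is $O(r^{\gamma(p-1)-\sigma})$.

For $\rho\notin[r/2,2r]$, use $|U(r)-U(\rho)|\le C\min\{1,\max(r,\rho)^\gamma\}$ and $k(r,\rho)\le C\max(r,\rho)^{-N-\sigma}$. We obtain
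$$|AU(r)|\le C\big(1+r^{\gamma(p-1)-\sigma}\big)\log(1/r).$$
Since $\gamma(p-1)=(\sigma-\alpha)/s>\sigma-\alpha$, this is $o(r^{-\alpha})$. Equation (1) would require $AU\asymp r^{-\alpha}$.

**Case $\alpha=0$, $p\neq2$.** Now $\gamma=p/(p-1)$. The function $\Gamma(\rho)=\rho^{-b}$ satisfies $A\Gamma(1)=0$, because the integrand in (10) is odd. For small $\varepsilon$ put
$$f(\rho)=\frac{U(\rho/\varepsilon)}{U(1/\varepsilon)}=\Gamma(\rho)\left(\frac{1+\varepsilon^\gamma}{1+(\varepsilon/\rho)^\gamma}\right)^{b/\gamma}.$$
If a multiple of $U$ solved (1), scaling would give
$$Af(1)\asymp\varepsilon^{b(q-p)-\sigma}=\varepsilon^{\sigma/(p-1)}.\tag{11}$$

We estimate $Af(1)-A\Gamma(1)$ directly. The region $\rho>\frac12$ contributes $O(\varepsilon^\gamma)$. For $\rho<\frac12$ we have $1\le f\le\Gamma$ and
$$(\Gamma-1)^{p-1}-(f-1)^{p-1}\asymp\Gamma^{p-2}(\Gamma-f)\asymp\rho^{\sigma-N}\min\{1,(\varepsilon/\rho)^\gamma\}.$$
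Therefore
$$Af(1)=I_\varepsilon+O(\varepsilon^\gamma),\qquad I_\varepsilon\asymp\int_0^{1/2}\rho^{\sigma-1}\min\{1,(\varepsilon/\rho)^\gamma\}\,d\rho .$$

If $p<2$, then $\gamma>2>\sigma$. So $Af(1)\asymp\varepsilon^\sigma$, which is much larger than (11).

If $p>2$, then $|Af(1)|\le C\varepsilon^{\min(\sigma,\gamma)}\log(1/\varepsilon)$. This is much smaller than (11), because $\min(\sigma,\gamma)>\sigma/(p-1)$. ∎
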